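\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\mr}{\mathrm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Jord}{\mathrm{Jord}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

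\begin{document}

\title[Surjectivity and depth for classical groups]{Surjectivity and depth in the local Langlands correspondence for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aubert, Moussaoui and Solleveld used Hecke algebras to construct a local Langlands correspondence for classical groups. Over local function fields their construction needs a hypothesis on depths, and it is only known to be injective. We remove the hypothesis and show that the correspondence is bijective in every characteristic, including two. We also prove that it preserves depth over every non-archimedean local field of odd residue characteristic. Our input is the endoscopic classification over $p$-adic fields. For general spin groups a part of that classification remains an assumption.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field, with residue field of cardinality $q$ and characteristic $p$. By a classical group over $F$ we mean a symplectic, special orthogonal, general spin or unitary group $G$, not necessarily quasi-split. If $G$ comes from a quadratic space of even dimension, $G^+$ denotes the orthogonal or general pin group. Otherwise $G^+ = G$.

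For $p$-adic $F$, endoscopy classifies the supercuspidal representations of $G^+$. Starting from there, Aubert, Moussaoui and Solleveld \cite{AMS} identified the Hecke algebra $\mc H(\mf s)$ of each Bernstein block of $G$ with the Hecke algebra $\mc H(\mf s^\vee,q^{1/2})$ of a Bernstein component of the space $\Phi_e(G)$ of enhanced $L$-parameters. This gives a bijection $\Irr(G) \to \Phi_e(G)$.

They approach local function fields through close $p$-adic fields, and there two problems remain. Firstly, one must bound the depth of a parameter in terms of the depth of the representation, uniformly in the field. This is assumed in \cite[Hypothesis 2.2]{AMS}. Secondly, even under that hypothesis \cite[Theorem C]{AMS} only provides an injection. Surjectivity calls for a uniform bound in the other direction. We solve both problems.

Our input from the $p$-adic theory is Theorem \ref{thm:padic}. It is known for symplectic, orthogonal and unitary groups, and for the representations of general (s)pin groups on which the central element $-1$ acts trivially. \emph{For the remaining representations of general (s)pin groups our results, like those of \cite{AMS}, assume the $p$-adic theory.} This proviso is empty when $F$ has characteristic two.

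\begin{thmintro}\label{thm:A}
\textup{(see Theorem \ref{thm:main})} \\
Let $G$ be a classical group over a local function field, and fix a Whittaker datum for its quasi-split form. There is a canonical bijection $\pi \mapsto (\phi_\pi,\epsilon_\pi)$ from the irreducible unitary supercuspidal representations of $G^+$ to the bounded cuspidal enhanced $L$-parameters of $G^+$. The Jordan blocks and the central character of $\pi$ determine $\phi_\pi$, and normalized intertwining operators determine $\epsilon_\pi$.
\end{thmintro}

In particular the bijection does not depend on the $p$-adic fields used in the proof. It leads to the following strengthening of \cite[Theorems B and C]{AMS}.

\begin{thmintro}\label{thm:B}
\textup{(see Paragraph \ref{par:all})} \\
Let $G$ and the Whittaker datum be as in Theorem \ref{thm:A}.
\enuma{
\item There is a bijection $\mf s \mapsto \mf s^\vee$ between the Bernstein components of $\Irr(G)$ and those of $\Phi_e(G)$, and $\mc H(\mf s)^{\mr{op}} \cong \mc H(\mf s^\vee,q^{1/2})$.
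\item The resulting map $\Irr(G) \to \Phi_e(G)$ is bijective. It commutes with the cuspidal support maps. It matches supercuspidal, essentially square-integrable and tempered representations with cuspidal, discrete and bounded parameters, respectively.
\item The same holds for $G^+$. The bijection for $G^+$ is canonical, and the one for $G$ is canonical up to the action of $G^+/G$.
}
\end{thmintro}

For split symplectic and special orthogonal groups, with restrictions on $p$ that exclude $p=2$, a correspondence over function fields is due to Ganapathy and Varma \cite{GaVa}. Parameters have also been attached to representations in \cite{GaLo,GeLa}, without a description of the image or the fibres.

Next we turn to the depth hypothesis itself. We write $d(\cdot)$ for depth. Let $b$ be the depth of the character, of order at most two, attached to the splitting field of the quasi-split form of $G$. Thus $b = 0$ unless $G$ is wildly ramified.

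\begin{thmintro}\label{thm:C}
\textup{(see Section \ref{sec:depth})} \\
Let $G$ be a classical group over any non-archimedean local field, and let $\pi \in \Irr(G)$.
\enuma{
\item If $p$ is odd, then $d(\phi_\pi) = d(\pi)$.
\item If $p = 2$, then $d(\phi_\pi) \leq \frac32 d(\pi) + b$. The factor $\frac32$ can be omitted when $G$ is symplectic or comes from a quadratic space of even dimension.
}
\end{thmintro}

This proves \cite[Hypothesis 2.2]{AMS}, with the optimal bound for odd $p$. For $p=2$ one has to regard $b$ as part of the fixed group, because $d(\phi_\pi) \geq b$ for all $\pi$. Part (a) fails for $p = 2$, already for $\mr{Sp}_2$ \cite{AMPS}. We do not claim that the constants in part (b) are optimal.

For large $p$, Oi \cite{Oi} proved depth preservation for $p$-adic unitary groups, and for the other quasi-split classical groups he determined the maximal depth in an $L$-packet. For symplectic groups, part (a) also follows from the ramification theorem of Blondel, Henniart and Stevens \cite{BHS}. Under tameness assumptions Cotner and Feng \cite{CoFe} show that the Fargues--Scholze parametrization preserves depth; see \cite{DHKZ} for its comparison with the endoscopic one. Li-Huerta \cite{LH} bounds the depth of Fargues--Scholze parameters for quasi-split groups along close fields.

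All our estimates pass through Harish-Chandra's $\mu$-function for the Levi subgroup $\GL_k \times G$ of a larger classical group $H$, with $k$ very large. The main new argument is the one behind surjectivity. Suppose that $\pi$ has a fixed parameter but a large level $\ell$. A residue of $\mu$ gives a discrete series representation $\Delta$ of $H$ whose formal degree is $O(q^{c\ell})$, with $c$ independent of $k$. On the other hand, the Euler--Poincar\'e formula of Schneider and Stuhler shows that this formal degree is divisible, up to a bounded denominator, by a power of $p$ of size about $q^{k\ell/2}$ or more. For large $k$ these two facts bound $\ell$. No construction of supercuspidal representations is involved, which is why $p=2$ is allowed.

Section \ref{sec:groups} states the $p$-adic input. Section \ref{sec:close} sets up close fields in a form that covers $G^+$ and normalized intertwining operators. The bound on the level is proven in Section \ref{sec:level}, and Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:param}. Depths are compared in Section \ref{sec:depth}.

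\section{Classical groups}\label{sec:groups}

\subsection{Groups and Langlands parameters} \

Let $\mf o$ be the ring of integers of $F$ and $\varpi$ a uniformizer. On all extensions of $F$ we use the valuation with $v(\varpi) = 1$. We fix a character $\psi$ of $F$ which is trivial on $\mf o$ but not on $\varpi^{-1}\mf o$.

Let $V$ be a nondegenerate symplectic or quadratic space over $E = F$, or a nondegenerate hermitian space over a separable quadratic extension $E/F$. In characteristic two it is essential to use quadratic forms instead of bilinear forms. We exclude the quadratic hyperbolic plane, which in a Levi subgroup is counted as a factor $\GL_1$. Let $G$ be $\mr{Sp}(V)$, $\SO(V)$, $\mr{GSpin}(V)$ or $\mr U(V)$.

For $k \geq 1$ let $H$ be the group of the same kind for $X \oplus V \oplus X^*$, where $X$ and $X^*$ are dual isotropic spaces of dimension $k$. The stabilizers of $X$ and $X^*$ are opposite parabolic subgroups $P = MN$ and $\bar P = M \bar N$, with
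\[
M = \GL_k(E) \times G, \qquad M^+ = \GL_k(E) \times G^+ .
\]
We regard $V$ as a pure inner twist of a quasi-split space $V^*$. We put $e(V) = 1$ if the twist is trivial and $e(V) = -1$ otherwise. We fix compatible pinnings of the groups attached to $V^*$ and the spaces $X \oplus V^* \oplus X^*$. Together with $\psi$ these provide the Whittaker datum. For general pin groups we scale the quadratic form so that the reflection which fixes the pinning comes from a vector of norm one. This does not change $G$.

Let $m$ be the dimension of the standard representation of $G^\vee$. A bounded discrete $L$-parameter for $G^+$ consists of
\begin{itemize}
\item a unitary character $\omega$ of $F^\times$, which is trivial unless $G = \mr{GSpin}(V)$;
\item a multiplicity-free $m$-dimensional representation $\phi$ of $\mb W_E \times \SL_2(\C)$, all of whose summands are self-dual with similitude character $\omega$ (conjugate-dual if $E \neq F$) and have the sign of $G^\vee$.
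\end{itemize}
When $G^\vee$ has orthogonal type, $\det \phi$ is prescribed by $\omega$ and $V$. We suppress $\omega$ from the notation.

Write $\phi = \bigoplus_{(\rho,a) \in \Jord(\phi)} \phi_\rho \otimes P_a$. Here $\phi_\rho$ is the parameter of a unitary supercuspidal representation $\rho$ of $\GL_{d_\rho}(E)$, and $P_a$ is the irreducible $\SL_2(\C)$-representation of dimension $a$. An enhancement is a map $\epsilon \colon \Jord(\phi) \to \{\pm 1\}$. It is relevant if the product of its values is $e(V)$. The pair $(\phi,\epsilon)$ is cuspidal if for each $(\rho,a) \in \Jord(\phi)$:
\begin{itemize}
\item when $a > 2$, also $(\rho,a-2) \in \Jord(\phi)$ and $\epsilon(\rho,a-2) = -\epsilon(\rho,a)$;
\item when $a = 2$, $\epsilon(\rho,a) = -1$.
\end{itemize}

\subsection{The correspondence over $p$-adic fields} \

The following definitions make sense for every $F$. Supercuspidal representations will always be irreducible. Let $\pi$ be a unitary supercuspidal representation of $G^+$. Denote the generalized Steinberg representations by $\delta(\rho,a)$, and normalized parabolic induction by $I_P$ or $\times$. The set $\Jord(\pi)$ consists of the $(\rho,a)$ for which $\delta(\rho,a) \times \pi$ is irreducible, while $\delta(\rho,a') \times \pi$ is reducible for some $a' \equiv a \bmod 2$.

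For a discrete series representation $\tau$ of $\GL_k(E)$ we put $\sigma_s = \tau |\det|_E^s \otimes \pi$ and $\sigma = \sigma_0$. We endow $N$ and $\bar N$ with the Haar measures given by $\vol(\mf o) = 1$ and the volume forms of a Chevalley basis. The standard intertwining operators and the $\mu$-function are the rational functions of $q^{-s}$ defined by
\[
J_{\bar P|P}(\sigma_s) f (h) = \int_{\bar N} f(\bar n h) \, d\bar n, \qquad
J_{P|\bar P}(\sigma_s) J_{\bar P|P}(\sigma_s) = \mu(\sigma_s)^{-1} ,
\]
see \cite{Wal}. The function $\mu$ does not change if we replace $H^+$ by $H$ and $\pi$ by a constituent of $\pi|_G$. On the Galois side there is the representation
\[
\mb r(\tau,\phi) = \Ind_{\mb W_E}^{\mb W_F}(\phi_\tau \otimes \phi^\vee) \oplus \mb r_2(\phi_\tau)
\]
of dimension $\dim N$. Here $\mb r_2$ is $\wedge^2 \otimes \omega^{-1}$ if $G^\vee$ has orthogonal type, $\mr{Sym}^2 \otimes \omega^{-1}$ if $G^\vee$ has symplectic type, and the Asai representation of sign $(-1)^m$ if $G$ is unitary. We abbreviate $\mb r_s = \mb r(\tau|\det|_E^s,\phi)$.

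The pinning provides a representative $\tilde w \in H^+$ for the Weyl element that exchanges $X$ and $X^*$, see \cite[\S 2.3--2.4]{Art}. It centralizes $G^+$, so it makes sense for every pure inner twist. Suppose that $\tilde w \sigma \cong \sigma$. Let $\mc A \otimes 1 \colon \tilde w \sigma \to \sigma$ be the isomorphism for which $\mc A$ fixes the Whittaker functional of $\tau$. Given a parameter $\phi$ for $\pi$, the normalized intertwining operator on $I_{P^+}^{H^+}(\sigma_s)$ is
\begin{equation}\label{eq:N}
\mc N(\sigma_s) f(h) = \frac{\varepsilon(0,\mb r_s,\psi) L(1,\mb r_s)}{\lambda(w,\psi) L(0,\mb r_s)} \,
(\mc A \otimes 1) \big( J_{\bar P|P}(\sigma_s) f (\tilde w^{-1} h) \big) ,
\end{equation}
where $\lambda(w,\psi)$ is the usual product of Langlands $\lambda$-factors.

\begin{thm}\label{thm:padic}
\textup{[Arthur, M\oe glin, and others]} \\
Let $F$ be $p$-adic. There is a bijection $\pi \mapsto (\phi_\pi,\epsilon_\pi)$ from the unitary supercuspidal representations of $G^+$ to the relevant cuspidal pairs, with the following properties.
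\enuma{
\item $\Jord(\phi_\pi) = \Jord(\pi)$, and for general (s)pin groups $F^\times$ acts on $\pi$ by $\omega$. When $G^+ \neq G$, the representation $\pi|_G$ is reducible if and only if $a d_\rho$ is even for all $(\rho,a) \in \Jord(\pi)$.
\item For every unitary supercuspidal $\tau$ we have
$\mu(\sigma_s) = \gamma(0,\mb r_s,\psi) \gamma(0,\mb r_s^\vee,\psi^{-1})$.
\item Let $\tau = \delta(\rho,a)$ with $(\rho,a) \in \Jord(\pi)$. Then $\mc N(\sigma_s)$ is regular at $s = 0$. Its value is the scalar $\epsilon_\pi(\rho,a)$ times a fixed sign, which depends only on $k$, $e(V)$ and the type of $G$.
}
\end{thm}

Part (b) is Langlands' formula for the Plancherel measure, and part (c) is a case of the local intertwining relation. For quasi-split groups see \cite[\S 2.2--2.4]{Art} and \cite{Mok,AGIKMS}, and for pure inner twists see \cite{KMSW,MoRe,ChZo,Ish}. The statements about Jordan blocks and cuspidality are due to M\oe glin \cite{Moe}; compare \cite[Theorem 2.1]{AMS}. The weighted fundamental lemma on which these works rest is treated in \cite{Hal}.

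Let $\nu$ be the spinor norm of a general (s)pin group. If $\omega(-1) = 1$, then $\omega = \chi^2$ for a unitary character $\chi$. Twisting by $\chi \circ \nu$ changes neither $\mb r_s$ nor $\mu$ nor $\mc N$, because $\nu(\tilde w) = 1$. So for such $\omega$ the theorem follows from the orthogonal case. For $\omega(-1) = -1$ it is not fully documented, see \cite{EmHa}, and we assume all three parts.

Let $\Sw$ denote the Swan conductor, the sum of the slopes. Part (b) implies
\begin{equation}\label{eq:muinf}
\lim_{\mr{Re}(s) \to \infty} \mu(\sigma_s) = q^{\dim N + \Sw\, \mb r(\tau,\phi_\pi)} .
\end{equation}
Indeed, $\gamma$-factors only depend on the semisimplified parameter. A ramified irreducible constituent $\xi$ contributes the constant $q^{\dim \xi + \Sw\, \xi}$. An unramified character with Frobenius eigenvalue $z$ contributes $\frac{(1-z)(1-z^{-1})}{(1-z/q)(1-z^{-1}/q)}$, which tends to $q$. We also see that $\mu(\sigma_s)$ is constant if $\mb r(\tau,\phi_\pi)$ has no inertia invariants.

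\section{The method of close local fields}\label{sec:close}

In Sections \ref{sec:close}--\ref{sec:param}, $F$ has characteristic $p$. The ideas in this section go back to Deligne \cite{Del} and Kazhdan \cite{Kaz}, with extensions in \cite{Gan,GaVa}. As in \cite{LH}, we handle a whole sequence of fields at once. We view representations of $\SO(V)$ and $\mr O(V)$ as representations of $\mr{GSpin}(V)$ and $\mr{GPin}(V)$ with $\omega = 1$.

\subsection{Approximations} \

Choose $p$-adic fields $F_i$ $(i \geq 1)$ with uniformizers $\varpi_i$, and isomorphisms $\mf o_i/\varpi_i^i \cong \mf o/\varpi^i$ that send $\varpi_i$ to $\varpi$. Choose characters $\psi_i$ of $F_i/\mf o_i$ that match $\psi$ on $\varpi^{-i}\mf o/\mf o$. Fix a nonprincipal ultrafilter on the index set. From now on, \emph{statements involving $i$ are meant for almost all $i$}, that is, for $i$ in a member of the ultrafilter.

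Let $R$ be the ring of bounded sequences in the ultraproduct of the $F_i$. It is a localization of the ultraproduct of the $\mf o_i$, so it is a henselian valuation ring. The above isomorphisms give a surjection $\lim \colon R \to F$, whose kernel is the maximal ideal. An affine $R$-scheme $\mb Y$ of finite presentation yields $F_i$-schemes $\mb Y_i$, and $\mb Y(R)$ consists of the bounded sequences in the $\mb Y_i(F_i)$. We use two general facts.
\begin{itemize}
\item[(H)] Let $f \colon \mb Y \to \mb Y'$ be smooth at $\lim y$, where $y \in \mb Y(R)$, and let $I \subsetneq R$ be an ideal. Every $y' \equiv f(y) \bmod I$ equals $f(\tilde y)$ for some $\tilde y \equiv y \bmod I$. If $\mb Y$ is smooth, $\lim \colon \mb Y(R) \to \mb Y(F)$ is onto.
\item[(T)] For each compact open $C \subset \mb Y(F)$ there are compact open $C_i \subset \mb Y_i(F_i)$ whose ultraproduct is $\lim^{-1}(C)$. We call $C_i$ the transfer of $C$.
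\end{itemize}
The first is Hensel's lemma. The second is clear for balls, and $C$ is a finite union of balls. For smooth group schemes it follows that transfer respects subgroups, products, cosets and indices.

We lift $E$, $V^*$, the pinnings and the torsor that defines $V$ to $R$, which is possible by smoothness. If that torsor is trivial, we lift it trivially. This gives smooth $R$-models of all the groups in Section \ref{sec:groups}, groups $G_i, H_i, \ldots$ over $F_i$, and elements $\tilde w_i$ with limit $\tilde w$. The volume forms on $N$ and $\bar N$ lift as well, so transfer preserves volumes in these groups. On the other groups we choose Haar measures with the same property.

By \cite{Del}, for each $c$ there are isomorphisms $\mb W_F/\mb W_F^c \cong \mb W_{F_i}/\mb W_{F_i}^c$, canonical up to inner automorphisms. They match $E$ with $E_i$, and likewise for the discriminant algebra of $V$. They respect class field theory, ramification filtrations and local factors. So each parameter $\phi$ over $F$ has a transfer $\phi_i$, and we can identify the enhancements of $\phi$ with those of $\phi_i$.

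Choose a Witt decomposition of $V$ and lift it to $R$. The anisotropic kernel stays anisotropic over $F_i$. In fact any unbounded sequence in it has unbounded norms, for otherwise rescaling would produce an isotropic vector in the limit. Let $\Lambda$ be the standard maximal lattice for this Witt decomposition. Its anisotropic part is defined by a bound on the norm, so its transfer $\Lambda_i$ is again a maximal lattice. An isometry $V_i \cong V_i^*$ can be chosen to respect maximal lattices, and then it has a limit. Hence
\begin{equation}\label{eq:eV}
e(V_i) = e(V) .
\end{equation}

\subsection{Limits of representations} \

Let $A$ be the Clifford algebra of $\Lambda$ in the quadratic case, and $\End_{\mf o_E}(\Lambda)$ otherwise. Let $K_0$ be the stabilizer of $\Lambda$ in $G^+$, and put $K_j = G^+ \cap (1 + \varpi^j A)$ for $j \geq 1$. The $K_j$ lie in $G$, are normal in $K_0$, and have Iwahori decompositions for all standard parabolic subgroups. Their transfers $K_{j,i}$ are the analogous subgroups of $G_i^+$. We use the same notations for $H^+$ and $\GL_k(E)$, to which this paragraph applies as well. Let $Z$ be the central subgroup $\varpi^\Z$ for general (s)pin and general linear groups, and $Z = 1$ otherwise.

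We have the Iwasawa decomposition and the Cartan decomposition $G^+ = K_0 S^+ K_0$. Here $S^+$ is the finitely generated monoid of dominant diagonal elements whose entries are powers of a uniformizer of $E$. Over $F_i$ this is in \cite[Chapter III]{Sat}, and over $F$ it follows by taking limits. Let $e_j$ be the idempotent of $K_j$ and put $T_a = e_j a e_j$. Then $T_a T_{a'} = T_{aa'}$ for $a,a' \in S^+$. This has two standard consequences.
\begin{itemize}
\item The Hecke algebra $\mc H(G^+,K_j)$ is generated by $K_0/K_j$ and the $T_a$ for generators $a$ of $S^+$.
\item An irreducible $\pi$ with $\pi^{K_j} \neq 0$ is supercuspidal if and only if $T_a$ is nilpotent on $\pi^{K_j}$ for each noncentral generator $a$.
\end{itemize}

\begin{lem}\label{lem:zeta}
For $j \geq 1$ there are surjective algebra homomorphisms $\zeta_i \colon \mc H(G^+,K_j) \to \mc H(G_i^+,K_{j,i})$ such that, for each double coset $C$, $\zeta_i(1_C) = 1_{C_i}$ for almost all $i$. The same holds modulo $Z$.
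\end{lem}
\begin{proof}
Any one relation between the functions $1_C$ holds for their transfers, by (T). The algebra $\mc H(G^+,K_j)$ is a finite module over a finitely generated central subalgebra \cite{Ber}, so it is finitely presented. This gives $\zeta_i$. Its image contains the above generators.
\end{proof}

Let $\pi$ and $\pi_i$ be admissible representations of $G^+$ and $G_i^+$. We write $\pi_i \to \pi$ if there is a linear map $x \mapsto (x_i)$ from $\pi$ to the ultraproduct of the $\pi_i$ such that:
\begin{itemize}
\item it sends $\pi(\lim g_i) x$ to $(\pi_i(g_i) x_i)$, for every bounded sequence $(g_i)$;
\item for each $j$, it sends a basis of $\pi^{K_j}$ to a basis of $\pi_i^{K_{j,i}}$.
\end{itemize}
Since $\mc H(G^+,K_j)$ is finitely generated, we then have isomorphisms of modules
\begin{equation}\label{eq:mod}
\pi^{K_j} \cong \zeta_i^* \big( \pi_i^{K_{j,i}} \big) .
\end{equation}
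We say that $(\pi_i)$ has bounded level if $\pi_i^{K_{j,i}} \neq 0$ for some $j$ independent of $i$.

\begin{prop}\label{prop:limit}
\enuma{
\item For every supercuspidal $\pi$ there are supercuspidal $\pi_i$ with $\pi_i \to \pi$. The sequence and its limit determine each other.
\item A sequence of supercuspidal representations of bounded level, on which $Z$ acts by a fixed character, has a supercuspidal limit.
\item Parabolic induction preserves convergence. For the family $I_P(\sigma_s)$ and fixed $j$, the isomorphism \eqref{eq:mod} holds for all $s$ simultaneously.
\item Let $\rho_i \to \rho$ and $\pi_i \to \pi$ be supercuspidal representations of a general linear group and of $G^+$. Then $\phi_{\rho_i}$ is the transfer of $\phi_\rho$, and $\delta(\rho_i,a) \to \delta(\rho,a)$. Further $\delta(\rho,a) \times \pi$ is irreducible if and only if $\delta(\rho_i,a) \times \pi_i$ is.
}
\end{prop}
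\begin{proof}
(a) After an unramified twist we may work modulo $Z$. Take $j$ with $\pi^{K_j} \neq 0$. The simple algebra $\End_\C(\pi^{K_j})$ is a direct factor of $\mc H(G^+/Z,K_j)$, and $\zeta_i$ does not kill its unit. So $\pi^{K_j} = \zeta_i^*(\pi_i^{K_{j,i}})$ for a unique irreducible $\pi_i$. The nilpotence criterion shows that $\pi_i$ is supercuspidal.

For $j' > j$, the map $\zeta_i$ for $K_{j'}$ restricts to that for $K_j$. Hence $j'$ gives the same $\pi_i$, and the isomorphism of $K_j$-invariants extends uniquely to the $K_{j'}$-invariants. These isomorphisms define $x \mapsto (x_i)$. It is equivariant because $g$ acts on $\pi^{K_j}$ as the function $1_{gK_j}/\vol(K_j)$, which lies in some $\mc H(G^+,K_{j'})$. Uniqueness follows from \eqref{eq:mod}.

(b) The module $\zeta_i^*(\pi_i^{K_{j,i}})$ is simple, and by the nilpotence criterion it comes from a supercuspidal representation of $G^+$. There are only finitely many of those with $K_j$-fixed vectors and a given $Z$-character \cite{Ber}. One of them occurs for almost all $i$, and we apply part (a) to it.

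(c) The $K_j$-invariants of an induced representation are equivariant functions on $K_0/K_j$, with values in the $K_j \cap M$-invariants of the inducing representation. Thus they are identified over $F$ and $F_i$. The action of $g$ is computed from finitely many equations $hg = yh'$ with $h,h' \in K_0$ and $y \in P^+$. These lift to $R$, and unramified characters take the same values on $y$ and on its lifts.

(d) For general linear groups $\zeta_i$ is Kazhdan's isomorphism, as one sees on the generators. So the first claim is \cite[Theorem 6.1]{ABPS}.

Let $\Pi_i \to \Pi$ be induced from convergent supercuspidal representations of a standard Levi subgroup. The Jacquet module of any irreducible subquotient contains a Weyl conjugate of the inducing representation. By Jacquet's lemma there is a $j$, independent of $i$, such that all these subquotients have vectors fixed by $K_j$ or $K_{j,i}$. Now \eqref{eq:mod} identifies the lattices of subrepresentations of $\Pi$ and $\Pi_i$. This is compatible with increasing $j$, so corresponding subrepresentations converge. The remaining claims follow, since $\delta(\rho,a)$ is the unique irreducible subrepresentation of such a $\Pi$.
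\end{proof}

\begin{lem}\label{lem:J}
Let $\tau_i \to \tau$ be discrete series representations as in Proposition \ref{prop:limit}.d, and let $\pi_i \to \pi$ be supercuspidal.
\enuma{
\item $\mu(\sigma_{i,s}) = \mu(\sigma_s)$ as functions of $s$.
\item Suppose that $\tilde w \sigma \cong \sigma$, and use $\phi$ and its transfer $\phi_i$ in \eqref{eq:N}. Then, for each $j$, the operators $\mc N(\sigma_s)$ and $\mc N(\sigma_{i,s})$ agree on the $K_j$-invariants, as functions of $s$.
}
\end{lem}
\begin{proof}
(a) Let $j$ be large. For generic $s$ the representations induced from $\sigma_s$ along $P^+$ and $\bar P^+$ are irreducible. By Proposition \ref{prop:limit}.c, both $J_{\bar P|P}(\sigma_s)$ and $J_{\bar P|P}(\sigma_{i,s})$ intertwine their $K_j$-invariants, so these operators are proportional. For a $K_j$-invariant $f$ supported on $P^+K_j$, both satisfy $Jf(1) = \vol(K_j \cap \bar N) f(1)$. Hence they are equal. The same goes for $J_{P|\bar P}$.

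(b) The local factors agree by \cite{Del}, and $\lim \tilde w_i = \tilde w$. It remains to compare the maps $\mc A$. By \eqref{eq:mod} there are isomorphisms $\mc A_i \otimes 1 \colon \tilde w_i \sigma_i \to \sigma_i$ with $(\mc A x)_i = \mc A_i x_i$. We must show that $\mc A_i$ fixes the Whittaker functional $W_i$ of $\tau_i$.

The conductor of $\tau_i$ does not depend on $i$. By the theory of essential vectors \cite{JPSS}, $W_i$ is nonzero on $\tau_i^{K_{j,i}}$ for a fixed $j$. So $x \mapsto (W_i(x_i))$ is a nonzero Whittaker functional on $\tau$, with values in the ultrapower of $\C$. By uniqueness it is a constant multiple of the Whittaker functional $W$ of $\tau$. For $x$ with $W(x) \neq 0$ we get $W_i(\mc A_i x_i) = W_i(x_i) \neq 0$. As $W_i \circ \mc A_i$ is a multiple of $W_i$, it equals $W_i$.
\end{proof}

\section{Bounding the level with formal degrees}\label{sec:level}

\begin{thm}\label{thm:level}
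Let $\phi$ be a bounded discrete parameter for $G^+$, and let $\pi_i$ be unitary supercuspidal representations of $G_i^+$ with parameters $\phi_i$. Then $(\pi_i)$ has bounded level.
\end{thm}

We replace $\pi_i$ by a constituent of its restriction to $G_i$. In this section $K_0$ and $K_j$ are taken in the connected group $H$. After an unramified twist we may assume that $Z$ acts trivially. Volumes and formal degrees, denoted $\deg$, are taken modulo $Z$. The letter $c$ stands for positive constants that may depend on $k$ but not on $i$. By Schur orthogonality, a discrete series representation $\xi$ satisfies
\begin{equation}\label{eq:schur}
\deg(\xi) \leq c \, \vol(K)^{-1} \quad \text{if $\xi$ has an eigenvector for the compact open subgroup } K .
\end{equation}

\subsection{An auxiliary discrete series representation} \

There are arbitrarily large $k$, even if $E = F$, and unitary supercuspidal representations $\tau$ of $\GL_k(E)$ such that $\mb r_2(\phi_\tau)$ contains the trivial representation. To see this, let $L_0/F$ be unramified of large odd prime degree. Let $L$ be the unramified quadratic extension of $L_0$ if $E = F$, and let $L = L_0E$ otherwise. Take a unitary character $\chi$ of $L^\times$ whose restriction to $L_0^\times$ is $\omega \circ N_{L_0/F}$, possibly multiplied by the quadratic character of $L/L_0$. We can arrange that no nontrivial element of $\mr{Gal}(L/E)$ fixes $\chi$, since that excludes only finitely many cosets of subgroups of infinite index. Then $\phi_\tau = \Ind_{\mb W_L}^{\mb W_E} \chi$ is irreducible, and it is self-dual with similitude character $\omega$ or conjugate-dual. The two choices for $\chi|_{L_0^\times}$ give the two signs.

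Fix such a $\tau$ with $k > \max(m,2)$, take $\tau_i \to \tau$ and put $\sigma_i = \tau_i \otimes \pi_i$. The next lemma is a rank one case of the residue calculus in \cite{Hei}. We include a proof to keep track of the constants.

\begin{lem}\label{lem:residue}
Some $I_P(\sigma_{i,s})$ has a square-integrable subquotient $\Delta_i$ with $\deg(\Delta_i) \leq c \deg(\pi_i)$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:padic}.b and \cite{Del}, the function $\mu(\sigma_{i,s})$ does not depend on $i$. As $k > m$, only $\mb r_2$ contributes $L$-factors to it, and it has a pole at $s = 1/2$. So $I_P(\sigma_{i,1/2})$ has a square-integrable subquotient \cite{Hei}.

We drop the index $i$. The isomorphism classes of the $\sigma_s$ form a copy of $\C^\times$. We use the coordinate $z$ with $z = 1$ at $\sigma$ and $|z| < 1$ for $\mr{Re}(s) > 0$. The nontrivial Weyl element acts by $z \mapsto z^{-1}$. The central element $a = \varpi$ of $\GL_k(E)$ acts on $\sigma_s$ by $\tau(a) z^t$, for some integer $t > 0$. Each square-integrable subquotient $\Delta$ of an $I_P(\sigma_s)$ has an irreducible Jacquet module, with a coordinate $z_\Delta$.

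Let $e$ be the idempotent in the Bernstein centre of $H/Z$ attached to this family. Take $j$ with $D = \dim \sigma^{K_j \cap M} \neq 0$, and put $f_n = e \, T_{a^n}$. Since $e e_j$ has compact support, $f_n(1) = 0$ for large $n$. By \cite{Cas}, the trace of $T_{a^n}$ on a representation is $\delta_P(a)^{n/2}$ times the trace of $a^n$ on the $K_j \cap M$-invariants of its normalized Jacquet module. Apply the Plancherel formula \cite{Wal} to $f_n$ and divide by $D \tau(a)^n \delta_P(a)^{n/2}$. For large $n$ we obtain
\[
0 = \sum_\Delta \deg(\Delta) z_\Delta^{tn} + c_0 \deg(\sigma) \oint_{|z|=1} \frac{z^{tn} + z^{-tn}}{2} \, \mu(z) \frac{dz}{2\pi \sqrt{-1} \, z} .
\]
When $H$ carries the product measure of $\bar N M N$, the constant $c_0$ only involves indices of character lattices, and it is bounded in terms of $k$.

The function $\mu(z) = \mu(z^{-1})$ is regular on the unit circle and at $0$. So the integral is the sum of the residues of $z^{tn}\mu(z) \, dz/z$ in $0 < |z| < 1$. The right hand side is thus an exponential polynomial in $n$, and it must vanish for $n = 0$ as well:
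\[
\sum\nolimits_\Delta \deg(\Delta) = - c_0 \deg(\sigma) \sum\nolimits_{0<|y|<1} \mr{Res}_{z=y} \, \mu(z) \, dz/z .
\]
These residues do not depend on $i$, and $\deg(\tau_i)$ is bounded by \eqref{eq:schur}.
\end{proof}

\subsection{Divisibility of formal degrees} \

Let $\kappa_i$ be an irreducible $K_{0,i}$-subrepresentation of $\Delta_i$ of minimal dimension.

\begin{lem}\label{lem:EP}
$\dim \kappa_i \leq c \deg(\Delta_i)$.
\end{lem}
\begin{proof}
We drop the index $i$ and work modulo $Z$. By the Cartan decomposition $K_0$ is a maximal compact subgroup. So it is the stabilizer of a point in the closure of a chamber of the building. Let $I^+ \subset K_0$ be the pro-$p$ Iwahori subgroup of that chamber. The formula of Schneider and Stuhler (\cite[\S III.4]{ScSt}, see also \cite{Mey}) reads
\[
\deg(\Delta) = \sum\nolimits_{\mc F} (-1)^{\dim \mc F} \, \vol(P_{\mc F})^{-1} \dim \Delta^{U_{\mc F}} .
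\]
Here $\mc F$ runs over faces of the chamber that represent the $H$-orbits of facets, $P_{\mc F}$ is the stabilizer of $\mc F$, and $U_{\mc F}$ is a suitable open normal subgroup of $P_{\mc F}$.

The indices of $I^+$ in $K_0$ and in the $P_{\mc F}$ are bounded by an integer $c_1$, which depends only on $q$ and $\dim H$. The dimension of each irreducible representation of $I^+$ is a power of $p$. Let $p^n$ be the smallest such dimension that occurs in $\Delta$. It divides every $\dim \Delta^{U_{\mc F}}$. Hence the positive number $\deg(\Delta) \vol(I^+)$ lies in $(p^n / c_1!) \Z$, and
\[
p^n \leq c_1! \, \deg(\Delta) \vol(K_0) .
\]
An $I^+$-stable subspace of dimension $p^n$ generates a $K_0$-representation of dimension at most $c_1 p^n$. Finally, $\vol(K_0)$ does not depend on $i$.
\end{proof}

Let $\nu$ be the spinor norm on $H$ in the quadratic case, and the determinant otherwise. Its kernel $H'$ is simply connected and absolutely almost simple. Let $\ell_i \geq 1$ be the smallest integer such that $\Delta_i$ has a nonzero vector fixed by $K_{\ell_i,i} \cap H'_i$.

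\begin{lem}\label{lem:dim}
If $(\ell_i)$ is unbounded, then $\log_q \dim \kappa_i \geq (k-1)\ell_i/2 - c$.
\end{lem}
\begin{proof}
By the minimality of $\ell_i$ there are $g_i \in K_{\ell_i - 1,i} \cap H'_i$ with $\kappa_i(g_i) \neq 1$. The sequence $(\varpi_i^{\ell_i})$ generates a proper ideal $I$ of $R$, and $g = (g_i)$ is congruent to $1$ modulo $I$.

Let $U \cong E^{k-1}$ be the unipotent radical of the standard parabolic subgroup of type $(k-1,1)$ in $\GL_k(E)$. Let $U'$ be the root subgroup for $2e_1$ if $H$ is symplectic, and let $U' = U$ otherwise. In all cases $\mr{Lie}(U')$ contains a long root vector over $\bar F$.

The conjugates of a long root vector $X_\alpha$ span $\mr{Lie}(H')$, in any characteristic. Indeed, if $\beta$ and $\alpha + \beta$ are short roots, the linear term of $\mr{Ad}(x_\beta(t)) X_\alpha$ is $\pm X_{\alpha+\beta}$. So the span contains all root vectors. Then it contains the differentials of all coroots, and these span the Lie algebra of a maximal torus because $H'$ is simply connected.

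As $K_0 \cap H'$ is Zariski dense in $H'$, there are $h_1,\ldots,h_n \in K_0$ such that
\[
(U')^n \to H' \colon (u_1,\ldots,u_n) \mapsto h_1 u_1 h_1^{-1} \cdots h_n u_n h_n^{-1}
\]
is smooth at the identity. Lift the $h_a$ to $R$. By (H), $g$ is the image of a tuple that is congruent to $1$ modulo $I$. Since $\ker \kappa_i$ is normal in $K_{0,i}$, the representation $\kappa_i$ is nontrivial on an element of $U'_i$ whose coordinates have valuation at least $\ell_i - c$.

In the symplectic case we write this element as $x_{2e_1}(t^2 y)$, with $y \in \mf o_i$ and $v(t) \geq \ell_i/2 - c$. For suitable signs
\[
[x_{e_1 - e_k}(t), x_{2e_k}(\pm y)] = x_{e_1+e_k}(\pm ty) \, x_{2e_1}(t^2y) .
\]
So $\kappa_i$ is nontrivial on $x_{e_1-e_k}(t)$ or on $x_{e_1+e_k}(\pm ty)$, and the latter is $K_{0,i}$-conjugate to $x_{e_1-e_k}(\pm ty)$.

Thus in all cases the restriction of $\kappa_i$ to $U_i \cap K_{0,i} = \mf o_{E_i}^{k-1}$ contains a character which is nontrivial on $\varpi_i^{n_i} \mf o_{E_i}^{k-1}$, where $n_i \geq \ell_i/2 - c$. The group $\GL_{k-1}(\mf o_{E_i}) \subset K_{0,i}$ acts transitively on the characters of a given exact conductor. Hence $\kappa_i$ contains at least $q^{(k-1)n_i}$ different characters.
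\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $n_A$ be the $\mf o$-rank of the algebra $A$ attached to $V$. It does not depend on $k$, so we may choose $k > 2 n_A + 1$.

The group $K_{\ell_i,i}$ acts on the $K_{\ell_i,i} \cap H'_i$-invariants of $\Delta_i$ through $\nu$. So there is a unitary character $\chi_i$ such that $\Delta_i \otimes \chi_i \circ \nu$ has a $K_{\ell_i,i}$-fixed vector. By the Iwasawa decomposition,
\begin{equation}\label{eq:twist}
\sigma_i \otimes \chi_i \circ \nu \text{ has a nonzero vector fixed by } K_{\ell_i,i} \cap M_i .
\end{equation}
In particular $\pi_i$ has an eigenvector for $K_{\ell_i,i} \cap G_i$. That group has index at most $q^{n_A \ell_i}$ in $K_{1,i} \cap G_i$. Lemmas \ref{lem:EP} and \ref{lem:residue} and \eqref{eq:schur} give
\[
\log_q \dim \kappa_i \leq n_A \ell_i + c .
\]
Since $(k-1)/2 > n_A$, Lemma \ref{lem:dim} shows that $(\ell_i)$ is bounded.

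It remains to control $\chi_i$. For $H$ symplectic there is nothing to do. Otherwise $\chi_i \circ \nu$ restricts to $\chi'_i \circ \det$ on $\GL_k(E_i)$, where $\chi'_i = \chi_i$ in the quadratic case and $\chi'_i(x) = \chi_i(x/\bar x)$ in the hermitian case. By \eqref{eq:twist}, both $\tau_i$ and $\tau_i \otimes \chi'_i \circ \det$ have bounded level. The correspondence for $\GL_k$ preserves depth \cite[Proposition 4.2]{ABPS}, so $\chi'_i$ has bounded conductor. The map $x \mapsto x/\bar x$ to the norm one torus is smooth, so by (H) the conductor of $\chi_i$ is bounded too. Now \eqref{eq:twist} says that $(\pi_i)$ has bounded level.
\end{proof}

\section{Parametrization over local function fields}\label{sec:param}

\subsection{Supercuspidal representations} \

\begin{thm}\label{thm:main}
Theorem \ref{thm:padic} holds over every local function field $F$. The bijection is uniquely determined by its properties (a) and (c).
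\end{thm}
\begin{proof}
Let $\pi$ be a unitary supercuspidal representation of $G^+$, and take $\pi_i \to \pi$. In the general (s)pin case $F_i^\times$ acts on $\pi_i$ by the transfer of the character $\omega$ of $\pi$. In particular $\pi_i$ is unitary.

Apply Lemma \ref{lem:J}.a with $\tau$ the trivial character of $\GL_1(E)$. By \eqref{eq:muinf}, the Swan conductor of $\mb r(1,\phi_{\pi_i})$ does not depend on $i$. So the slopes of $\phi_{\pi_i}$ are bounded, and $\phi_{\pi_i}$ is the transfer of a discrete parameter over $F$ with bounded slopes and similitude character $\omega$. There are only finitely many such parameters. Indeed, up to unramified twists $\mb W_E$ has finitely many irreducible representations of bounded dimension and slope, and at most two twists of each satisfy the duality condition. Hence there is one pair $(\phi,\epsilon)$ over $F$ with
\[
(\phi_{\pi_i},\epsilon_{\pi_i}) = (\phi_i,\epsilon) \quad \text{for almost all } i .
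\]
It is cuspidal, and by \eqref{eq:eV} it is relevant. We define $(\phi_\pi,\epsilon_\pi) = (\phi,\epsilon)$.

This map is injective by Theorem \ref{thm:padic} and Proposition \ref{prop:limit}.a. For surjectivity, let $(\phi,\epsilon)$ be relevant and cuspidal. So is $(\phi_i,\epsilon)$, which therefore belongs to a supercuspidal $\pi_i$. By Theorem \ref{thm:level} these have bounded level. By Proposition \ref{prop:limit}.b they have a limit $\pi$, and $\pi$ maps to $(\phi,\epsilon)$.

(a) By Proposition \ref{prop:limit}.d, $(\rho,a) \in \Jord(\pi)$ implies $(\rho_i,a) \in \Jord(\pi_i)$. Conversely, let $(\rho_i,a) \in \Jord(\pi_i)$. For dimension reasons $(\rho_i,a+2m) \notin \Jord(\pi_i)$, so $\delta(\rho_i,a+2m) \times \pi_i$ is reducible. Proposition \ref{prop:limit}.d, applied to $a$ and $a + 2m$, gives $(\rho,a) \in \Jord(\pi)$. As $\phi_{\rho_i}$ is the transfer of $\phi_\rho$, we conclude that $\Jord(\pi) = \Jord(\phi_\pi)$.

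Further, $\pi|_G$ is reducible if and only if $\pi$ is isomorphic to its twist by the nontrivial character of $G^+/G$. By Proposition \ref{prop:limit}.a this holds for $\pi$ if and only if it holds for $\pi_i$.

(b) and (c) follow from their counterparts over $F_i$, by Lemma \ref{lem:J} and \cite{Del}.

Finally, (a) determines $\phi_\pi$ in terms of $\pi$, and then (c) determines $\epsilon_\pi$.
\end{proof}

\subsection{Irreducible smooth representations} \
\label{par:all}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use the following reduction, which is established in \cite[\S 2.2, \S 3]{AMS} and summarized in the introduction of that paper. Suppose that the unitary supercuspidal representations of $G^+$, and of the smaller groups in the same family, inject into the relevant cuspidal pairs with property (a) of Theorem \ref{thm:padic}. Then there are an injection $\mf s \mapsto \mf s^\vee$, isomorphisms $\mc H(\mf s)^{\mr{op}} \cong \mc H(\mf s^\vee,q^{1/2})$ and bijections $\Irr(G)^{\mf s} \to \Phi_e(G)^{\mf s^\vee}$. These bijections have the compatibilities listed in Theorem \ref{thm:B}.b, and the same holds for $G^+$.

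Theorem \ref{thm:main} supplies this input, so \cite[Hypothesis 2.2]{AMS} is not needed. We must show that every $\mf s^\vee$ occurs. It is the inertial class of a cuspidal enhanced parameter of a Levi subgroup $G_- \times \prod_j \GL_{n_j}(E)$. After an unramified twist that parameter is bounded. Its factors for the general linear groups come from supercuspidal representations, by \cite{LRS}. The enhancement of its factor for $G_-$ extends to a relevant cuspidal enhancement for $G_-^+$. By Theorem \ref{thm:main} that comes from a supercuspidal representation of $G_-^+$. A constituent of its restriction to $G_-$ has the required parameter, by the construction in \cite[\S 2.2]{AMS}. So $\mf s \mapsto \mf s^\vee$ is onto, both for $G$ and for $G^+$.

The isomorphisms of Hecke algebras are made canonical in \cite[\S 4.3]{AMS} by choosing, for certain supercuspidal $\rho$ and $\pi$, one of two opposite involutions of $\rho \times \pi$. Over $p$-adic fields the choice is the normalized intertwining operator. Over $F$ we use the same formula \eqref{eq:N}, which gives an involution by Lemma \ref{lem:J}.b. Neither this choice nor Theorem \ref{thm:main} depends on the fields $F_i$.
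\end{proof}

\section{Comparison of depths}\label{sec:depth}

Now $F$ is any non-archimedean local field. By Theorem \ref{thm:main}, formula \eqref{eq:muinf} is available in all characteristics. Moy--Prasad filtrations \cite{MoPr,KaPr} are indexed by means of $v$, also for $\GL_k(E)$. The depth $d(\phi)$ is the largest slope of $\omega \oplus \Ind_{\mb W_E}^{\mb W_F} \phi$. We put $b_E = b$ if $G$ is unitary and $b_E = 0$ otherwise. We will use that for a representation $\xi$ of $\mb W_E$ with largest slope $e_{E/F} \, s$:
\begin{equation}\label{eq:herbrand}
\text{the largest slope of } \Ind_{\mb W_E}^{\mb W_F} \xi \text{ is } \max(b_E, s + b_E/2) .
\end{equation}

Parabolic induction preserves depth \cite{MoPr}, and the cuspidal support map does not change the restriction of a parameter to inertia. With \eqref{eq:herbrand} and depth preservation for general linear groups, this reduces Theorem \ref{thm:C} to unitary supercuspidal representations $\pi$ of $G$. We fix such a $\pi$ and write $r = d(\pi)$ and $\phi = \phi_\pi$. Notice that $d(\omega) \leq r$.

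\subsection{The $\mu$-function and volumes} \

The relation between $\mu$ and volumes below is modelled on \cite{BHK}.

\begin{lem}\label{lem:cover}
Let $C = C_{\bar N} C_M C_N$ be a compact open subgroup of $H$ with an Iwahori decomposition. Let $\theta$ be a character of $C$ which is trivial on $C_N$ and $C_{\bar N}$. Suppose that the unitary supercuspidal representation $\sigma$ of $M$ contains $\theta|_{C_M}$. Then, for all imaginary $s$,
\[
\mu(\sigma_s) \leq \vol(C_N)^{-1} \vol(C_{\bar N})^{-1} .
\]
Equality holds if, for all such $s$, every $\theta$-eigenvector in $I_{\bar P}(\sigma_s)$ is supported on $\bar P C$.
\end{lem}
\begin{proof}
By continuity we may assume that $J = J_{\bar P|P}(\sigma_s)$ is regular at $s$. Endow $I_P(\sigma_s)$ and $I_{\bar P}(\sigma_s)$ with the $L^2$-norms over $\bar N$ and $N$, respectively. The adjoint of $J$ is $J_{P|\bar P}(\sigma_s)$, so $\|Jf\|^2 = \mu(\sigma_s)^{-1} \|f\|^2$.

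Let $f$ be a $\theta$-eigenvector supported on $PC$, with $\|f(1)\| = 1$. Then $\|f\|^2 = \vol(C_{\bar N})$ and $Jf(1) = \vol(C_{\bar N}) f(1)$. As $Jf$ is a $\theta$-eigenvector,
\[
\|Jf\|^2 \geq \vol(C_N) \vol(C_{\bar N})^2 ,
\]
with equality if $Jf$ is supported on $\bar P C$.
\end{proof}

Let $z$ be a point of the extended building of $M$, embedded in that of $H$. Let $z_t$ be its translate by $t$ times the central cocharacter of $\GL_k(E)$. The groups $N_{z_t,u}$ increase with $t$ and exhaust $N$, while $M_{z_t,u}$ does not depend on $t$.

\begin{lem}\label{lem:vol}
For $u > 0$, the mean of $-\log_q \big( \vol(N_{z_t,u}) \vol(\bar N_{z_t,u}) \big)$ over $t \in \R/\Z$ is at most
\[
(2u+1) \dim N + bk + b_E \big( km + k(k-1)/2 \big) ,
\]
with equality if $b = 0$.
\end{lem}
\begin{proof}
The group $N_{z_t,u}$ consists of the integral points of a smooth model of $N$, whose special fibre has $q^{\dim N}$ points. So it has the same volume as its Lie algebra. Hence we have to average the valuation of the Chevalley volume form on a basis of $\mf n_{z_t,u} \oplus \bar{\mf n}_{z_t,u}$.

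This can be computed over the maximal unramified extension of $F$. There $H$ is quasi-split and the lattice is a direct sum over the pairs $\pm\alpha$ of indivisible roots \cite[\S 4]{BrTi}. We take a Chevalley valuation as origin. Each $\alpha(z_t)$ is an affine function of $t$ with slope $1$ or $2$. There are three kinds of roots.
\begin{enumerate}[(i)]
\item $U_\alpha \cong \mathbb G_a$. The contribution is $\lceil u - \alpha(z_t) \rceil + \lceil u + \alpha(z_t) \rceil$, with mean $2u+1$.
\item $U_\alpha$ is the additive group of the ramified splitting field, whose discriminant has valuation $b+1$. The contribution is $\lceil 2u - 2\alpha(z_t) \rceil + \lceil 2u + 2\alpha(z_t) \rceil + b + 1$, with mean $2(2u+1) + b$.
\item $U_\alpha = \{(x,y) : x \bar x = y + \bar y\}$, with valuation $v(y)/2$. The line $U_{2\alpha}$ is filtered by $v(y)$ and contributes $2u+1$ on average. The largest valuation of an element of trace one is $-b/2$, so $U_\alpha/U_{2\alpha}$ is filtered by $v(x) - b/4$. It contributes as in (ii), with $u + b/4$ instead of $u$. The total mean is $3(2u+1) + 2b$.
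\end{enumerate}
The last two kinds only occur for ramified groups. In the quadratic case there are $k$ pairs of kind (ii). In the hermitian case with $m$ even there are $km + k(k-1)/2$ pairs of kind (ii). For $m$ odd there are $k(m-1) + k(k-1)/2$ pairs of kind (ii) and $k$ of kind (iii).
\end{proof}

\subsection{The upper bound} \

Let $k$ be a prime that does not divide $2p$, let $n \geq 3$ be prime to $k$, and put $r' = n/k$. Such numbers are dense in $\R_{>0}$. We write $L_0 = F(\varpi^{1/k})$ and $L = L_0E$.

\begin{prop}\label{prop:upper}
Theorem \ref{thm:C}.b holds, and $d(\phi) \leq r$ if $p$ is odd.
\end{prop}
\begin{proof}
Let $s_1,\ldots,s_m$ be the slopes of $\phi|_{\mb W_E}$, divided by $e_{E/F}$. Take $r' > r$ different from all $s_j$. Let $\chi$ be a unitary character of $L^\times$ of depth $r'$, whose restriction to $\{x : v(x-1) \geq r'\}$ is $\mr{Gal}(L/L_0)$-invariant. Let $\tau$ be the supercuspidal representation of depth $r'$ with $\phi_\tau = \Ind_{\mb W_L}^{\mb W_E} \chi$. By the formula for the conductor of an induced representation,
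\[
\Sw \, \Ind_{\mb W_E}^{\mb W_F}(\phi_\tau \otimes \phi^\vee) = [E:F] \, k \sum\nolimits_j \max(r',s_j) + b_E km .
\]
On wild inertia $\phi_\tau$ is a sum of $k$ conjugates $\chi_1,\ldots,\chi_k$ of $\chi$. Their leading terms are in the ratios $\zeta^1 : \cdots : \zeta^k$, where $\zeta \in \bar{\mathbb F}_q$ has order $k$. For $a \neq a'$ we have $\zeta^a + \zeta^{a'} \neq 0$, because $k$ is odd. So each of the $k(k-1)/2$ pairs $\{a,a'\}$ contributes to $\mb r_2(\phi_\tau)$ a summand of dimension $[E:F]$, without invariants and with Swan conductor $[E:F] r' + b_E$.

For $\mr{Sym}^2$ and for the Asai representation there remains a summand of dimension $k$, induced from a character of $L_0^\times$. If $p$ is odd it has slope $r'$, because $2\zeta^a \neq 0$. If $p = 2$, we make that character ramified by multiplying $\chi$, if necessary, by a character of depth at most $2/k$.

Put $\eta = 1$ if $p = 2$ and this last summand is present, and $\eta = 0$ otherwise. Then $\mb r(\tau,\phi)$ has no inertia invariants, and
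\[
\Sw \, \mb r(\tau,\phi) \geq r' \dim N + [E:F] \, k \sum_{s_j > r'} (s_j - r') + b_E \Big( km + \frac{k(k-1)}{2} \Big) - \eta k r' .
\]
Choose $z$ such that $\sigma = \tau \otimes \pi$ has $M_{z,r'+}$-fixed vectors. As $H_{z_t,r'/2+}/H_{z_t,r'+}$ is abelian, $\bar N_{z_t,r'/2+} M_{z,r'+} N_{z_t,r'/2+}$ is a group. Apply Lemma \ref{lem:cover} to it with $\theta = 1$, and average over $t$. Since $\mu(\sigma_s)$ is constant, \eqref{eq:muinf} and Lemma \ref{lem:vol} give
\[
\Sw \, \mb r(\tau,\phi) \leq r' \dim N + bk + b_E \big( km + k(k-1)/2 \big) .
\]
We compare the two bounds, divide by $k$ and let $r'$ tend to $r$:
\[
[E:F] \sum\nolimits_{s_j > r} (s_j - r) \leq \eta r + b .
\]
For $\eta = 0$ this says $s_j \leq r + b$, as required. For unitary groups with $p = 2$ it gives $s_j \leq \frac32 r + b/2$, and we conclude with \eqref{eq:herbrand}. Finally, let $G^\vee$ have symplectic type, so that $b = 0$. The part of $\phi$ with a given slope $s_j > d(\omega)$ is a nondegenerate subspace, hence has even dimension. Thus $2(s_j - r) \leq r$.
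\end{proof}

\subsection{The lower bound for odd $p$} \

Let $p$ be odd. It remains to prove that $d(\phi) \geq r$. As $d(\phi) \geq d(\omega) \geq 0$, we may assume $r > d(\omega)$. For $u > d(\omega)$, a Moy--Prasad subgroup of level $u$ in a general spin group maps onto its analogue in the special orthogonal group, and $\omega$ is trivial on the kernel. So for general spin groups we construct all subgroups and characters below in the special orthogonal group, and pull them back.

The points $x$ of the building of $G$ are self-dual lattice functions on $V$, and the Moy--Prasad filtrations are induced by the associated filtration $(\mf a_{x,u})$ of $\End_E(V)$ \cite{Lem}. The characters of $G_{x,r}/G_{x,r+}$ are
\[
\psi_Y(1+y) = \psi \big( \tr_F(Yy)/2\varpi \big), \qquad Y \in \mf g_{x,-r} .
\]
The next lemma is a weak form of the existence of semisimple strata \cite{Ste}.

\begin{lem}\label{lem:stratum}
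The representation $\pi$ contains a character $\psi_Y$ of some $G_{x,r}$ with the following property. There is an orthogonal decomposition $V = V_0 \oplus V_1$, compatible with $x$, such that $V_1 \neq 0$, $Y V_0 = 0$, and $Y$ maps the lattice of level $u$ in $V_1$ onto that of level $u - r$, for all $u$.
\end{lem}
\begin{proof}
Start with any $\psi_Y$ contained in $\pi$. The depth $r$ is rational, so there is an even $l > 0$ with $lr \in \Z$. The element $y = \varpi^{lr} Y^l \in \mf a_{x,0}$ is self-adjoint. Hence $e = \lim_j y^{j!}$ is a self-adjoint idempotent in $\mf a_{x,0}$ that commutes with $Y$. Put $V_1 = eV$ and $V_0 = (1-e)V$. As $y$ is a unit on $V_1$, the condition on $Y|_{V_1}$ holds.

On the associated graded space of $V_0$, $Y$ induces a nilpotent skew-adjoint operator $\bar Y$. Its monodromy filtration $(W^j)$ is graded and self-dual, and $\bar Y W^j \subset W^{j+2}$. Refine the lattice function on $V_0$ by giving the part $W^j$ in degree $u$ the new level $u + j \varepsilon$, with $\varepsilon > 0$ small. This yields a point $x'$ with $G_{x',r} \subset G_{x,r}$ and $(1-e)Y \in \mf g_{x',(-r)+}$. So $\pi$ contains the character $\psi_{eY}$ of $G_{x',r}$. That character is nontrivial because $d(\pi) = r$, hence $V_1 \neq 0$.
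\end{proof}

\begin{prop}\label{prop:lower}
If $p$ is odd, then $d(\phi) \geq r$.
\end{prop}
\begin{proof}
Suppose that $d(\phi) < r$. Take $x$ and $Y$ as in Lemma \ref{lem:stratum}. Choose $r' = n/k < r$ such that $r' > \max(d(\phi), 2r/3)$ and $G_{x,r'} = G_{x,r}$. Identify $X$ with $L$, filtered by $v$, and put $\beta = \varpi^{-n/k} \in \End_E(X)$. This element is minimal over $E$. So there is a unitary supercuspidal $\tau$ of depth $r'$ that contains the character $1 + y \mapsto \psi(\tr_F(\beta y)/\varpi)$ of the filtration subgroup of level $r'$ \cite{BuKu}. All slopes of $\mb r(\tau,\phi)$ are at most $r'$, so
\begin{equation}\label{eq:small}
\Sw \, \mb r(\tau,\phi) \leq r' \dim N .
\end{equation}
We will contradict this by computing $\mu(\sigma_s)$ exactly, where $\sigma = \tau \otimes \pi$.

\textbf{Step 1: the groups $C_t$.}
Let $z$ be the point given by $x$ and the filtration of $X$. Let $B = (\beta,Y) \in \mf m$. Write $\mf n = \mf n^0 \oplus \mf n^1$, where $\mf n^1 \cong \Hom_E(V_1,X)$ and $\mf n^0$ is the sum of $\Hom_E(V_0,X)$ and $\mf n \cap \Hom_E(X^*,X)$. Decompose $\bar{\mf n}$ likewise. For the filtrations at any $z_t$ we have
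\begin{equation}\label{eq:ad}
[B,\mf n^0_u] = \mf n^0_{u-r'}, \qquad [B,\mf n^1_u] = \mf n^1_{u-r} .
\end{equation}
Indeed, on $\Hom_E(V,X)$ the map $\mr{ad}(B)$ is $y \mapsto \beta y - yY$. On $V_0$ the second term vanishes, and on $V_1$ it dominates. On $\Hom_E(X^*,X)$ the map is $\beta(1+T)$, where $T(y) = \beta^{-1} y \beta^*$ preserves the filtration and $T^k = 1$. As $k$ and $p$ are odd, $1+T$ has the inverse $\frac12 \sum_{j<k} (-T)^j$, which also preserves the filtration.

Let $C_t \subset H_{z_t,r'/2}$ be the subgroup that corresponds, under $H_{z_t,r'/2}/H_{z_t,r'} \cong \mf h_{z_t,r'/2}/\mf h_{z_t,r'}$, to the lattice
\[
\mf c_t = \bar{\mf n}^1_{r/2} \oplus \bar{\mf n}^0_{r'/2} \oplus \mf m_{r'} \oplus \mf n^0_{r'/2} \oplus \mf n^1_{r/2} .
\]
It has an Iwahori decomposition with $C_{t,M} = M_{z,r'}$ and $C_{t,N} = \exp(\mf c_t \cap \mf n)$, where $\exp(y) = 1 + y + y^2/2$. Call $t$ generic if $\mf c_t$ is constant near $t$. The other $t$ form a discrete set.

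Since $3r'/2 > r$, the character $\psi_B$ of $H_{z_t,r'}$ is well defined and invariant under $H_{z_t,r'/2}$. Its values on commutators in $H_{z_t,r'/2}$ are given by the pairing
\begin{equation}\label{eq:pair}
(y,y') \mapsto \psi \big( \tr_F([B,y] y')/2\varpi \big) .
\end{equation}
For generic $t$ this pairing is trivial on $\mf c_t$, by \eqref{eq:ad}. Then $C_t/\ker \psi_B$ is abelian, and $\psi_B$ extends to a character $\theta_t$ of $C_t$ which is trivial on $C_{t,N}$ and $C_{t,\bar N}$. Its restriction $\theta_M$ to $M_{z,r'}$ does not depend on $t$, and it occurs in $\sigma$.

\textbf{Step 2: for smooth $\Pi$ and generic $t$, the eigenspace $\Pi^{\theta_t}$ injects into the Jacquet module $\Pi_N$.}
We argue as in \cite{MoPr}. Let $t_0$ be nongeneric, and use the subscripts $-$ and $+$ for generic values just below and just above $t_0$. By \eqref{eq:ad}, \eqref{eq:pair} is a perfect pairing between $C_{+,N}/C_{-,N}$ and $C_{-,\bar N}/C_{+,\bar N}$. The characters $\theta_\pm$ agree on $C_+ \cap C_-$. That group contains $H_{z_{t_0},r'}$, on which both equal $\psi_B$.

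Let $f \in \Pi^{\theta_-}$ be nonzero. Its translates by $C_{+,N}/C_{-,N}$ are eigenvectors of $C_{-,\bar N}$ for different characters. So their sum is nonzero, and it lies in $\Pi^{\theta_+}$. Repeating this, we see that the average of $f$ over $C_{t,N}$ is nonzero for arbitrarily large $t$. Hence $f$ has nonzero image in $\Pi_N$.

\textbf{Step 3: computation of $\mu$.}
Take $\Pi = I_{\bar P}(\sigma_s)$. Up to unramified twists, the constituents of $\Pi_N$ are $\sigma$ and possibly one Weyl conjugate of $\sigma$. The $\GL_k(E)$-factor of the latter is $\bar\tau^\vee \otimes \omega \circ \det$, where the bar denotes $\mr{Gal}(E/F)$-conjugation. It contains the character attached to $-\beta$. If it also contained the character attached to $\beta$, then the cosets of $\beta$ and $-\beta$ modulo $\mf a_{(-r')+}$ would have conjugate elements. That is impossible, because $\varpi^n \beta^k = 1$ while $\varpi^n (-\beta)^k = -1$.

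So Step 2 gives $\dim \Pi^{\theta_t} \leq \dim \sigma^{\theta_M}$. The eigenvectors supported on $\bar P C_t$ already have that dimension. Therefore equality holds in Lemma \ref{lem:cover}, for every generic $t$. We average over $t$ with Lemma \ref{lem:vol}. Raising the level of $\mf n^1$ and $\bar{\mf n}^1$ from $r'/2$ to $r/2$ increases the mean by $(r - r') \dim \mf n^1$. Thus
\[
\log_q \mu(\sigma_s) = (r'+1) \dim N + (r-r') \dim \mf n^1
\]
for all imaginary $s$, and hence for all $s$. Since $V_1 \neq 0$, \eqref{eq:muinf} now contradicts \eqref{eq:small}.
\end{proof}

Propositions \ref{prop:upper} and \ref{prop:lower} complete the proof of Theorem \ref{thm:C}.

\end{document}
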